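\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\les}{\lesssim}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\wk}[1]{\lfloor #1\rfloor}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\dn}[1]{[\![#1]\!]}

\begin{document}

\title{Asymptotic Stability of Shock Waves\\ of the Vlasov--Poisson System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that collisionless shock waves can be nonlinearly asymptotically stable. The model is the one-dimensional Vlasov--Poisson system for ions, with an electron density that is an increasing function of the potential. We treat monotone shock waves of arbitrary amplitude which slow the ions down without reflecting them. If such a wave is spectrally stable, then every small localized Gevrey perturbation converges locally, at an exponential rate, to a translate of the wave, and the field radiated downstream decays by Landau damping. We verify spectral stability for a family of weak shock waves in a plasma with two electron temperatures and, for other electron densities, for shock waves with an arbitrarily large compression ratio.
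\end{abstract}

\begin{description}
\item[{\it Keywords:}] Vlasov--Poisson system, Collisionless shocks, Double layers, Landau damping
\item[{\it 2020 Mathematics Subject Classification:}] 35Q83, 35B35, 35C07, 76X05
\end{description}

\section{Introduction}

Electrostatic shock waves, also called double layers, connect two different homogeneous states of a collisionless plasma. On the time scale of the ions they are described by
\begin{gather}
\D_tf+v\D_xf-\D_x\phi\,\D_vf=0,\quad t>0,\ x\in\R,\ v\in\R,\label{eq1}\\
-\D_{xx}\phi+n(\phi)=\int_\R f\,dv,\quad t>0,\ x\in\R.\label{eq2}
\end{gather}
Here $f$ is the distribution of the ions, with any transverse velocities integrated out, and $\phi$ is the potential. The electron density $n$ is a given Gevrey function with $n'>0$. The usual choices are the Boltzmann relation $n=e^\phi$ and its version with two temperatures,
\begin{equation}\label{twoT}
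n(\phi)=(1-\nu)e^\phi+\nu e^{\phi/T_c},\quad 0<\nu<1,\quad 0<T_c<1.
\end{equation}

The physical theory starts from the steady waves of Bernstein, Greene, and Kruskal \cite{BGK} and from Sagdeev's study of collisionless shocks \cite{Sa}. Kinetic shock profiles were constructed by Montgomery and Joyce \cite{MJ}. Two electron temperatures are a standard source of double layers; see \cite{BFL}, and \cite{BHV} for layers of positive potential. Since the system is reversible and has no viscosity, it is not evident that a disturbed shock wave should ever recover its shape.

On the mathematical side, Suzuki, Takayama, and Zhang \cite{STZ} characterized the existence of shock waves for the two-species system and showed that they are unique up to translation. Guo and Strauss \cite{GS} proved nonlinear instability of solitary waves and shocks with an unstable state at infinity. The stability theorems for periodic BGK waves in \cite{GL,BGHP} are linear. Nonlinear asymptotic stability is known for homogeneous states on the torus \cite{MV}, for screened interactions in dimension three and higher \cite{BMM,HNR}, and for the vacuum of the screened system on the line \cite{Wei}. It is also known for sheaths \cite{STZ2,Ba}, where a wall absorbs the perturbation, and for shock profiles in models with viscosity or collisions \cite{DLZ,KKS,LWYZ}. We know of no earlier stability theorem for a collisionless shock wave of the Vlasov--Poisson system.

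This paper gives such a theorem. We show that spectral stability implies nonlinear asymptotic stability, with no restriction on the amplitude, and we compute the final shift to leading order (Theorem \ref{main}). We then construct two families of spectrally stable shock waves, for which the conclusion is unconditional (Theorems \ref{ex1} and \ref{ex2}). The role of viscosity is played by the ions themselves, which carry the disturbance downstream, where its field is damped by phase mixing. Reflected ions and kinetic electrons are not covered.

Several tools come from earlier work. Exponential weights are used as by Pego and Weinstein \cite{PW}. The gain of a derivative in Lemma \ref{kernel} is of the kind found by Han-Kwan and Rousset \cite{HR}. Wei \cite{Wei} treated the vacuum by prescribing both ends of the characteristics and using a Gevrey radius that is concave in time, and we use both devices. Near a shock wave, however, the linear response is not small and $x$-derivatives gain no decay. We therefore parametrize the characteristics by $x$, measure regularity only by $t\D_t$, and work in $L^2$ of space and time.

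Section \ref{S2} is concerned with nonlinear stability and Section \ref{S3} with spectral stability.

\medskip
\noindent{\bf Notation.}
We fix $s=101/100$. A function $g$ is {\it Gevrey} if $|g^{(j)}|\le C^{j+1}j!^s$ on each compact set. We write $\br t=1+|t|$, $(\psi,\chi)=\int\psi\chi\,dx$, $S=t\D_t$, and $P(z)=(2z)^{-1/2}$. The spaces $L^2_\ga$ and $H^{\pm1}_\ga$ consist of those $\psi$ for which $e^{-\ga x}\psi$ lies in $L^2(\R)$ and $H^{\pm1}(\R)$. The symbols $\les$ and $\asymp$ denote one-sided and two-sided bounds up to constants.

\section{Stability of Shock Waves}\label{S2}

By Galilean invariance we may work in the frame where the shock wave is at rest and the ions arrive from the left.

\begin{defn}\label{shock}
Let $U>0$, and let $\mu\ge0$ be a nonzero Gevrey function with compact support in $(U,\infty)$. Set
\[
\rho_0(\varphi)=\int\mu(k)P(k-\varphi)\,dk,\qquad V(\varphi)=\int_0^\varphi(n-\rho_0).
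\]
Assume that $V>0$ on $(0,U)$, and that $V=V'=0$ and $V''>0$ at $0$ and at $U$. A shock wave is a pair $(F,\Phi)$ such that
\[
\Phi'=\sqrt{2V(\Phi)},\quad \Phi(-\infty)=0,\quad\Phi(+\infty)=U,\quad F(x,v)=\mu\bigl(v^2/2+\Phi(x)\bigr)1_{v>0}.
\]
Its end states at $-\infty$ and $+\infty$ are denoted by $F^l$ and $F^r$.
\end{defn}

An ion of energy $k$ has speed $1/p(k,x)$, where $p(k,x)=P(k-\Phi(x))$. It goes from $y$ to $x$ in the time $T(k,y,x)=\int_y^xp(k,z)\,dz$. Its speeds at $-\infty$ and $+\infty$ are $v_l=\sqrt{2k}$ and $v_r=\sqrt{2(k-U)}$. For $i=0,1,2$, the linear response of $\int v^{1-i}f\,dv$ to a potential $e^{\la t}\psi(x)$ is $e^{\la t}R_i(\la)\psi$, where
\begin{gather*}
R_i(\la)=\int\mu'p^i\,dk-K_i(\la),\\
K_i(\la)\psi(x)=\la\int\mu'(k)p(k,x)^i\int_{-\infty}^xe^{-\la T(k,y,x)}p(k,y)\psi(y)\,dy\,dk .
\end{gather*}
The linearization of \eqref{eq2} is thus
\[
A(\la)=-\D_{xx}+n'(\Phi)-R_1(\la)=-\D_{xx}+V''(\Phi)+K_1(\la).
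\]
We have $A(0)\Phi'=0$. Since $\int p\Phi'dx=v_l-v_r$, an integration by parts gives
\begin{equation}\label{b}
b:=(A'(0)\Phi',\Phi')=\frac12\int\mu'\,(v_l-v_r)^2dk=\int\mu\,\frac{(v_l-v_r)^2}{v_lv_r}\,dk>0 .
\end{equation}

Let $I\subset(U,\infty)$ be a compact interval whose interior contains the support of $\mu$. Choose $v_\pm>0$ with $v_-<1/p<v_+$ on $I\times[-\infty,\infty]$. The following bounds are proved in subsection \ref{S2.2}.

\begin{lem}\label{kernel}
The kernel of $(\la\D_\la)^jK_i(\la)$ is supported in $y\le x$ and bounded by
\[
C^{j+1}j!^s\,\frac{|\la|}{(1+|\la|(x-y))^2}\max_{v_-\le v\le v_+}e^{-(x-y)\re\la/v}.
\]
If $\Phi$ is replaced by two functions with values in $[0,U]$, the kernels of $K_1$ differ by at most their $L^\infty$ distance times the bound for $j=0$. Moreover, $R_1(\la)\psi$ is obtained from $\psi'$ by a kernel dominated by $|\la|^{-1}$ times the bound for $j=0$.
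\end{lem}

For the end states we set $Z^{l,r}(\la,\ka)=\int\ka\,\D_vF^{l,r}(v)(\la+\ka v)^{-1}dv$.

\begin{defn}\label{spectral}
A shock wave is spectrally stable if the following hold:
\begin{enumerate}
\item[(S1)] $\inf\{|\omega^2+n'(U)-Z^r(\la,i\omega)|:\re\la>0,\ \omega\in\R\}>0$;
\item[(S2)] for some $\ga>0$ with $4\ga^2<\min\{V''(0),V''(U)\}$, the operator $A(\la):H^1_\ga\to H^{-1}_\ga$ is invertible whenever $\re\la\ge0$ and $\la\ne0$.
\end{enumerate}
\end{defn}

Condition (S1) is the Penrose condition for the downstream state. Condition (S2) excludes every nondecaying mode other than translation. Given $\Lambda>0$, we measure perturbations by
\[
\|h\|_*=\sup_{j\ge0}\ \sup_{x,v}\ \frac{e^{2\ga|x|}|\D_v^jh(x,v)|}{\Lambda^jj!^s}.
\]

\begin{thm}\label{main}
Let $(F,\Phi)$ be a spectrally stable shock wave. Let $\Lambda>0$ and $0<\delta\le1/100$, and let $I_0\subset(U,\infty)$ be compact. There are $\ve_0,c,C>0$ with the following property. Let $f_0=F+h\ge0$, where $h\in C^1$ has bounded first derivatives, is supported in $\{v>0,\ v^2/2+\Phi(x)\in I_0\}$, and satisfies $\ve:=\|h\|_*\le\ve_0$. Then \eqref{eq1}--\eqref{eq2} has a global classical solution with $f(0)=f_0$, and there is $x_*\in\R$ such that for all $t\ge0$, $x$, and $v$,
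\begin{gather}
|f(t,x+x_*,v)-F(x,v)|+|\phi(t,x+x_*)-\Phi(x)|\le C\ve\min\{1,e^{\ga(x-ct)}\},\label{dec1}\\
|\D_x^j\phi(t,x+x_*)-\D_x^j\Phi(x)|\le C\ve\br t^{-1-j/2+4\delta},\quad j=0,1.\label{dec2}
\end{gather}
The shift is given by
\begin{equation}\label{shift}
x_*=-\frac1b\iint h(x,v)\Bigl(v-\sqrt{v^2+2\Phi(x)-2U}\Bigr)dx\,dv+O(\ve^2).
\end{equation}
The solution is unique among bounded classical solutions with bounded velocity support.
\end{thm}

\begin{rem}\rm
No mass or orthogonality condition is imposed on $h$. By \eqref{shift} and \eqref{b}, ions added to the flow push the shock wave upstream.
\end{rem}

Subsection \ref{S2.1} introduces the norms. Subsections \ref{S2.2} and \ref{S2.3} contain the linear and nonlinear estimates, which are combined in subsection \ref{S2.4}. We enlarge $I$ so that its interior contains $I_0$, and $\Lambda$ so that $\|\D_xF\|_*+\|\D_{xx}F\|_*<\infty$.

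\subsection{Gevrey norms}\label{S2.1}

Put $q_1=(2/3)^{s-1}$ and fix $q\in(q_1,1)$. For $0<\vr\le1$ let $w_m=\vr^m/m!^{s-1}$. For a formal series $u=\sum u_m\sigma^m$ we define a weak norm and a scale of strong norms by
\begin{gather*}
\wk u=|u_0|+\sum_{m\ge1}\frac{(q\vr)^{m-1}}{m!^{s-1}}|u_m|,\\
[u]_\beta^2=\sum_{m\ge0}\br m^{2\beta}w_m^2|u_m|^2,\qquad \|u\|_\beta=\wk u+[u]_\beta .
\end{gather*}
Note that $\wk\sigma=1$, and that $\wk u\les\vr^{-1}[u]_\beta$ for every $\beta\in\R$.

\begin{lem}\label{series}
Let $0\le\beta\le2$. The following hold uniformly in $\vr$, also for series truncated at any order.
\begin{enumerate}[(i)]
\item We have $\wk{uv}\le\wk u\wk v$ and
\[
\|uv\|_\beta\les\|u\|_\beta\wk v+\wk u\|v\|_\beta,\qquad
[u\,\D_\sigma v]_0\les\vr^{-1}\bigl(\|u\|_0\wk v+\wk u\|v\|_s\bigr).
\]
\item Let $a_0=0$, $\vartheta\ge\max\{1,\wk a\}$, and $G_\vartheta(\sigma)=G(\vartheta\sigma)$. Then
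\[
\wk{G\circ a}\le\wk{G_\vartheta},\qquad\|G\circ a\|_\beta\les\|G_\vartheta\|_\beta+\wk{G_\vartheta}\|a\|_\beta .
\]
\item Let $G$ be a Gevrey function, let $u_0$ range over a compact subset of its domain, and let $\wk u\le M$. If $\vr$ is small in terms of $G$ and $M$, then $\wk{G(u)}\les1$ and $\|G(u)\|_\beta\les1+\|u\|_\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The weights of $\wk\cdot$ are submultiplicative. For $j\le m/2$ we have $w_m\le q_1^jw_jw_{m-j}$. The other two bounds follow from Young's inequality, together with $\sum q_1^jw_j|(\D_\sigma v)_j|\les\wk v$ and $[\D_\sigma v]_0\les\vr^{-1}[v]_s$.

(ii) For $m\ge1$, the coefficient $(G\circ a)_m$ is the sum of $G_ja_{l_1}\cdots a_{l_j}$ over $l_1+\dots+l_j=m$. Put $l_0=j$ and $\alpha_l=w_l|a_l|/\vr$. After multiplication by $w_m$, this term has modulus
\[
w_j|G_j|\,\alpha_{l_1}\cdots\alpha_{l_j}\,\Theta^{s-1},\qquad\Theta=l_0!\,l_1!\cdots l_j!/m!.
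\]
If $M\ge l$, then $M!\,l!/(M+l-1)!=\prod_{i=1}^{l-1}\frac{i+1}{M+i}\le(2/3)^{l-1}$. Start from the largest of $l_0,\dots,l_j$ and apply this to the other indices one at a time. Since $m-1=\sum_{i=0}^j(l_i-1)$, we obtain $\Theta^{s-1}\le\prod q_1^{l_i-1}$, where the product omits one largest index. In particular $\Theta\le1$, which gives the weak bound.

Let $\pi_l=q_1^{l-1}\alpha_l/\vartheta$. Then $\sum\pi_l\le1$ and $\sum l^4\pi_l\les1$. The terms in which $l_0$ is largest add up to at most $\sum_jw_j|G_j|\vartheta^j\pi^{*j}(m)$. We have $\sum_j\pi^{*j}(m)\le1$, because a strictly increasing random walk visits $m$ at most once. By convexity, $\sum_m(m/j)^4\pi^{*j}(m)\les1$. The Cauchy--Schwarz inequality bounds the contribution of these terms by $C[G_\vartheta]_\beta$. If instead some $l_i$ with $i\ge1$ is largest, then $m\le jl_i$. Young's inequality bounds this contribution by
\[
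C[a]_\beta\sum_jj^{1+\beta}q_1^{j-1}\vr^{-1}w_j|G_j|\vartheta^{j-1}\les[a]_\beta\wk{G_\vartheta}.
\]

(iii) Apply (ii) to $a=u-u_0$ and the Taylor series of $G$ at $u_0$.
\end{proof}

From now on the radius depends on time:
\[
\vr=\vr(t)=\frac{\vr_0}{1+t^\delta}.
\]
We first choose $\vr_0$ small and then $\ve_0$ small. For a function $\psi(t,x)$, the quantities $\wk\psi$, $[\psi]_\beta$, and $\|\psi\|_\beta$ at $(t,x)$ are the norms of the Taylor series $\sum\sigma^mS^m\psi/m!$ of $\psi(te^\sigma,x)$. Directly from the definitions,
\begin{equation}\label{shiftnorm}
[S\psi]_{\beta-s}\asymp\vr^{-1}[\psi-\psi_0]_\beta,\qquad[S\psi]_0\les t[\psi_t]_0,
\end{equation}
where $\psi_0$ is the constant term of the series. We use the weight
\[
W(t,x)=1+e^{\ga(ct-x)}+e^{\ga(x-v_+t)} .
\]
The constant $c\in(0,v_-/2]$ is chosen, and $v_+$ is enlarged, in the proof of Lemma \ref{linear}. The weight does not increase along paths with speed in $[v_-,v_+]$. Let
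\[
\tn\psi=\bigl\|\br t^{-2\delta}W[\psi]_0\bigr\|_{L^2((0,\infty)\times\R)},
\]
and define $\tn\psi_+$ in the same way with $W^{3/2}$ in place of $W$. Potentials and sources are measured by
\begin{align*}
\|\psi\|_{X_0}&=\tn\psi+\tn{\psi_x}+\tn{\psi_t}+\tn{\psi_{tx}},\qquad\|\psi\|_X=\|\psi\|_{X_0}+\|\psi_{xx}\|_{L^\infty},\\
\|N\|_Y&=\tn N_++\|N\|_{L^\infty}+\inf\{\tn{G_1}+\tn{G_2}:\D_tN=\D_xG_1+G_2\}.
\end{align*}

\begin{lem}\label{point}
Let $\|\psi\|_{X_0}\le1$. Then
\[
\wk\psi\les\br t^{-2/5}W^{-1},\qquad\wk{S\psi}+\wk{S^2\psi}\les\min\{t^{1/2},t^{-2/5}\}W^{-1}.
\]
These bounds remain true if $q$ is replaced by any $q'<1$. Furthermore, $|\psi(t,x)-\psi(0,y)|\les(t+|x-y|)^{1/2}$ for $t\le1$.
\end{lem}

\begin{proof}
Fix $q''\in(q',1)$. Each summand of $W$ is monotone in time. Hence there is an interval of length $\asymp t$, with endpoint $t$, on which this summand is at least its value at $t$ and $\vr\ge q''\vr(t)$. The Sobolev inequality on this interval and in $x$ gives
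\[
W(|S^m\psi|+|S^m\psi_t|)\les t^{-1/2}\br t^{2\delta}(m+1)!^s(q''\vr)^{-m-1}.
\]
For $t\ge1$ we sum over $m$. This loses at most $\vr^{-4}$, and $6\delta<1/10$. For $t\le1$ we use that the series of $S\psi$ is $te^\sigma$ times that of $\psi_t$, and we integrate $|\psi_t|\les t^{-1/2}/W$. The last assertion follows from this bound and $\psi(0)\in H^1$.
\end{proof}

\subsection{The linearized problem}\label{S2.2}

\begin{proof}[Proof of Lemma \ref{kernel}]
For fixed $y<x$, the quantity $z=T(k,y,x)/(x-y)$ is an average of the functions $P(k-\Phi)$. It is bounded and holomorphic in $k$ on a fixed neighborhood of $I$, and $\D_kz\asymp-1$ on $I$. With $z$ as the variable of integration, the kernel becomes
\[
\la\int B(z)e^{-\la(x-y)z}dz .
\]
Here $B$ is supported in $[1/v_+,1/v_-]$ and is Gevrey uniformly in $x$ and $y$. As an element of $C^2$, it is a Lipschitz function of $\Phi\in L^\infty$. Applying $\la\D_\la$ replaces $B$ by $-zB'$. Two integrations by parts now give the first two assertions. The same argument applies to the formula
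\begin{equation}\label{R1}
R_1(\la)\psi(x)=\int\mu'(k)p(k,x)\int_{-\infty}^xe^{-\la T}\psi'(y)\,dy\,dk,
\end{equation}
which follows from $\la p(k,y)e^{-\la T}=\D_ye^{-\la T}$.
\end{proof}

By Schur's test, $(\la\D_\la)^jK_i$ has norm at most $C^{j+1}j!^s$ in each of the following cases:
\begin{equation}\label{three}
L^2,\ \re\la\ge0;\qquad L^2_\ga,\ \re\la\ge-\ga v_-/2;\qquad L^2_{-\ga},\ \re\la\ge\ga v_+ .
\end{equation}
In the second case the same is true of $\la^{-1}(\la\D_\la)^jK_i$. In all three cases, $R_1$ has norm $O(1/|\la|)$ from the corresponding $H^1$ space to the $L^2$ space.

We extend functions by zero to $t<0$ and denote by $\mathbf A$ and $\mathbf R_i$ the operators with Laplace symbols $A$ and $R_i$. Explicitly,
\begin{equation}\label{Rtime}
\mathbf R_i\psi(t,x)=-\int\mu'(k)p(k,x)^i\Bigl(\psi(0,x_0)-\psi(t,x)+\int_0^t\psi_t\,d\tau\Bigr)dk .
\end{equation}
The inner integral is taken along the steady characteristic of energy $k$ that ends at $(t,x)$, and $(0,x_0)$ is its starting point.

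\begin{lem}\label{linear}
Let $\|N\|_Y<\infty$ and $\int_0^\infty(N,\Phi')dt=0$. If $\vr_0$ is small, the solution of $\mathbf A\psi=N$ satisfies $\|\psi\|_X+\sum_i\tn{\mathbf R_i\psi}\les\|N\|_Y$.
\end{lem}

\begin{proof}
{\it Step 1: the resolvent.} Since $n'>0$, and $n'>4\ga^2$ at $0$ and $U$, the Green function of $-\D_{xx}+n'(\Phi)$ is $O(e^{-2\ga|x-y|})$. For large $|\la|$, a single Neumann series therefore inverts $A(\la)$ in all the cases \eqref{three}. We enlarge $v_+$ so that this applies for $\re\la\ge\ga v_+$, and we define $\mathbf A^{-1}$ by the Laplace transform in this half-plane.

On $H^1_\ga$ the operator $A(0)$ is Fredholm of index zero, and $\Phi'$ spans its kernel and the kernel of its transpose. By \eqref{b}, $A^{-1}$ has a simple pole at $0$. In view of (S2), we can choose $c$ so small that
\[
A(\la)^{-1}-(b\la)^{-1}\Phi'(\cdot,\Phi'):L^2_\ga\to H^1_\ga
\]
is bounded and holomorphic for $\re\la>-\ga c$.

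{\it Step 2: the basic estimate.} Write $\D_t^{-1}=\int_0^t$. We claim that $\mathbf A\psi=G$ implies
\begin{equation}\label{basic}
\|W\psi\|+\|W\psi_x\|\les\|WG\|+\|e^{\ga ct}\D_t^{-1}(G,\Phi')\|,
\end{equation}
where the norms are $L^2$ norms over $0<t<t_1$ and the constant is independent of $t_1$. Bounded holomorphic symbols define causal operators. Hence Step 1 and Plancherel's theorem give the claim for the two exponential summands of $W$.

For the summand $1$, let $A^R$ be the operator formed with $\Phi(\max\{x,R\})$ in place of $\Phi$. As $R\to\infty$, Lemma \ref{kernel} shows that it converges in norm to the Fourier multiplier in (S1), uniformly for $\re\la>0$. Fix $R$ so that its inverse is uniformly bounded from $H^{-1}$ to $H^1$. Let $\chi$ be smooth, with $\chi=0$ for $x\le R$ and $\chi=1$ for $x\ge R+1$. Since the kernel of $K_1$ is supported in $y\le x$,
\[
A^R(\chi\psi)=A(\chi\psi)=\chi A\psi+[A,\chi]\psi .
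\]
The $H^{-1}$ norm of the commutator is at most $C\|\psi\|_{L^2(-\infty,R+1)}$, which the weight $e^{\ga(ct-x)}$ controls. This proves \eqref{basic}. Integrating its square with respect to $t_1$, we may insert any nonincreasing function of $t$ as an additional weight.

{\it Step 3: higher derivatives.} The commutator of $S$ with the operator of symbol $K_1$ has symbol $-\la\D_\la K_1$. If $\mathbf K^{(j)}$ has symbol $(-\la\D_\la)^jK_1$, then
\[
\mathbf AS^m\psi=S^mN-\sum_{j=1}^m\binom mj\mathbf K^{(j)}S^{m-j}\psi .
\]
Apply \eqref{basic} inductively with the weight $\br t^{-2\delta}\vr^m/m!^s$, and call the left side $\mathcal E_m$. Using the bounds for $(\la\D_\la)^jK_1$ and $\la^{-1}(\la\D_\la)^jK_1$, we find
\[
\mathcal E_m\le C\mathcal N_m+\sum_{j=1}^mC^{j+1}\vr_0^j\,\mathcal E_{m-j},
\]
where $\mathcal N_m$ is the weighted right side of \eqref{basic} for $G=S^mN$. For $g=(N,\Phi')$, integration by parts gives
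\[
\D_t^{-1}S^mg=\sum_{j<m}(-1)^{m-1-j}\,tS^jg-(-1)^m\int_t^\infty g .
\]
Moreover, $|S^jg|\les e^{-3\ga ct/2}\|W^{3/2}S^jN\|_{L^2_x}$. Hence $\|\mathcal N_m\|_{\ell^2}\les\tn N_+$. For small $\vr_0$ we obtain $\tn\psi+\tn{\psi_x}\les\tn N_+$. The same commutation gives $\tn{\mathbf R_i\psi}\les\tn\psi$.

{\it Step 4: the remaining norms.} The linearized continuity equation is $\D_t\mathbf R_1\psi=-\D_x\mathbf R_0\psi$. Thus for $t>0$,
\[
(-\D_{xx}+n'(\Phi))\psi_t=\D_tN-\D_x\mathbf R_0\psi .
\]
Inverting at each fixed time bounds $\tn{\psi_t}+\tn{\psi_{tx}}$. Finally, $\psi_{xx}=n'(\Phi)\psi-\mathbf R_1\psi-N$ is bounded by \eqref{Rtime} and Lemma \ref{point}.
\end{proof}

\subsection{The nonlinear terms}\label{S2.3}

Here the potential is regarded as given. Let $\|\psi\|_X\le\ve$ and $\|h\|_*\le\ve$, where $h$ is supported in $v>0$ at energies in a fixed compact subset of the interior of $I$. Let $f$ solve \eqref{eq1} with $\phi=\Phi+\psi$ and $f(0)=F+h$. For $i=0,1,2$ we put
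\[
M_i=\int v^{1-i}(f-F)\,dv,\qquad N_i=M_i-D_i[h]-\mathbf R_i\psi,
\]
where $D_i[h]$ is the value of $M_i$ for $\psi=0$.

\begin{lem}\label{nonlinear}
If $\vr_0$ and then $\ve$ are small, we have $|f-F|\les\ve/W$ and
\[
\tn{D_i[h]}_++\|D_i[h]\|_{L^\infty}\les\|h\|_*,\qquad\tn{N_i}_++\|N_i\|_{L^\infty}\les\ve^2 .
\]
In particular, $\|D_1[h]\|_Y\les\|h\|_*$ and $\|N_1\|_Y\les\ve^2$.
\end{lem}

\begin{proof}
The last sentence follows from the others, because $\D_tD_1=-\D_xD_0$ and $\D_tN_1=-\D_xN_0$.

Call $(t,x,x_0)$ {\it admissible} if $T(k,x_0,x)=t$ for some $k\in I$. Then $x-x_0\asymp t$. For such a triple we look for the characteristic from $(0,x_0)$ to $(te^\sigma,x)$. We parametrize it by $y=x_0+\theta(x-x_0)$ with $0\le\theta\le1$. Let $e^{L(\theta)}$ be the time at which it passes $y$. Along it write $v^2/2+\Phi=k+u(\theta)$ with $u(0)=0$. Since $du/dy=-\psi_x$, the equations are
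\begin{gather}
e^{L(\theta)}=(x-x_0)\int_0^\theta P(k+u-\Phi)\,d\theta',\qquad e^{L(1)}=te^\sigma,\label{ch1}\\
u(\theta)=\psi(0,x_0)-\psi\circ L+\int_0^\theta r\,(S\psi\circ L)\,\frac{d\theta'}{\theta'},\qquad r=\theta\D_\theta L .\label{ch2}
\end{gather}
Here $G\circ L=G(e^L,y)$. We regard $k,u,L,r$ as series in $\sigma$, with the radius $\vr(t)$. They are truncated at an arbitrary order, so all norms are finite, and no constant depends on this order. Let $\bar k,\bar L,\bar r$ be the values given by \eqref{ch1} for $u=0$. Let $\bar u$ be the right side of \eqref{ch2} evaluated at $\bar L,\bar r$. For $0\le\alpha\le1$ we write
\[
L_\alpha=(1-\alpha)\bar L+\alpha L=\log\tau_\alpha+a^\alpha,
\]
where the series $a^\alpha$ has no constant term.

\smallskip
{\it Step 1: the equation \eqref{ch1}.} The functions $\bar k$, $\bar r$, and $a^0$ are holomorphic and uniformly bounded on a fixed disk in $\sigma$. On this disk $a^0-\sigma=O(1-\theta)$. With $\bar p=P(\bar k-\Phi)$ at $\sigma=0$, the linear coefficient of $a^0$ is
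\[
a^0_1=\frac{\int_0^\theta\bar p^3\big/\int_0^\theta\bar p}{\int_0^1\bar p^3\big/\int_0^1\bar p}.
\]
It is bounded below by a positive constant. It is at most $1$, because the ions slow down and so $\bar p$ increases. Consequently
\begin{equation}\label{convex}
\wk{a^0}\le1+C\vr_0(1-\theta).
\end{equation}

Now let $u$ be given, with $\wk u_\infty:=\sup_\theta\wk u$ small. Put $z=k-\bar k+u$. By Taylor's formula, the condition at $\theta=1$ reads
\[
(k-\bar k)\int_0^1P'(\bar k-\Phi)=-\int_0^1P'(\bar k-\Phi)u+\int_0^1z^2G(z),
\]
where Lemma \ref{series} gives $\wk{G(z)}\les1$ and $\|G(z)\|_s\les1+\|z\|_s$. The contraction principle in the weak norm determines $k$. The series $k$, $L$, and $r$ are Lipschitz functions of $u$ in the weak norm, uniformly in $\theta$ and $\vr_0$. Since $L=\bar L$ at $\theta=1$,
\begin{equation}\label{weakL}
\wk{k-\bar k}+\wk{r-\bar r}\les\wk u_\infty,\qquad\wk{L-\bar L}\les(1-\theta)\wk u_\infty .
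\end{equation}
By Lemma \ref{series} (i), $\|z^2G(z)\|_s\les\wk u_\infty\|z\|_s$. Hence, if $k^{\rm lin}$ denotes the part of $k$ that is linear in $u$,
\begin{equation}\label{strongk}
\|k-\bar k\|_s\les\int_0^1\|u\|_s,\qquad\|k-\bar k-k^{\rm lin}\|_s\les\wk u_\infty\int_0^1\|u\|_s .
\end{equation}
Both $r$ and $L-\log(y-x_0)$ are analytic functions of $P(k+u-\Phi)$ and of its average over $[0,\theta]$. Therefore
\begin{equation}\label{strongL}
E(\theta):=\|L-\bar L\|_s+\|r-\bar r\|_s\les\|u(\theta)\|_s+\frac1\theta\int_0^\theta\|u\|_s+\int_0^1\|u\|_s .
\end{equation}

\smallskip
{\it Step 2: the equation \eqref{ch2} in the weak norm.} The paths $(\tau_\alpha,y)$ have speed in $[v_-,v_+]$. Thus $\tau_\alpha\asymp\theta t$, $t-\tau_\alpha\asymp(1-\theta)t$, and $W(\tau_\alpha,y)\ge W(t,x)$. Also $W(\tau_\alpha,y)\ge e^{\ga|x_0|/2}$ if $|x_0|\ge2v_+\tau_\alpha$. It follows that
\begin{equation}\label{Wloc}
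W(\tau_\alpha,y)^{-1}\les W(t,x)^{-3/4}\bigl(1+|x_0|/\br{\theta t}\bigr)^{-1}.
\end{equation}
Set
\[
\eta=\ve\,W(t,x)^{-3/4}\br{x_0}^{-1/3},\qquad\Omega(\theta)=\theta^{-1/2}+\theta^{-1}\min\{(\theta t)^{1/2},(\theta t)^{-1/15}\}.
\]
Then $\theta\Omega\les1$ and $\int_\theta^1\Omega\les1-\theta$. By Lemma \ref{point} and \eqref{Wloc}, at the point $(\tau_\alpha,y)$ we have
\begin{equation}\label{weakpsi}
\wk\psi\les\eta,\qquad\wk{S\psi}+\wk{S^2\psi}\les\eta\,\theta\Omega .
\end{equation}
This also holds with a fixed $q'\in(q,1)$ in place of $q$. On a small ball of $u$, \eqref{convex} and \eqref{weakL} give $\wk{a^\alpha}\le q'/q$. Since $\vr(t)\le\vr(\tau_\alpha)$, Lemma \ref{series} (ii) transfers \eqref{weakpsi} to the compositions $S^j\psi\circ L_\alpha$. Differences are estimated by
\begin{equation}\label{diff}
G\circ L-G\circ\bar L=(L-\bar L)\int_0^1SG\circ L_\alpha\,d\alpha
\end{equation}
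and by the same formula for two arbitrary elements of the ball. The right side of \eqref{ch2} is thus a contraction with constant $O(\eta)$. Its fixed point satisfies
\begin{equation}\label{weaku}
\wk u_\infty\les\eta,\qquad\wk{u-\bar u}_\infty\les\eta^2 .
\end{equation}
For $t\le1$, Lemma \ref{point} also gives $\wk u_\infty\les\ve t^{1/2}$.

Truncation at order zero yields an actual characteristic. It is smooth in $t$ by the implicit function theorem. Its Taylor coefficients in $\sigma$ are determined recursively by \eqref{ch1}--\eqref{ch2}, so they are the coefficients of the series just found.

\smallskip
{\it Step 3: the gain from the decreasing radius.} By \eqref{convex} and \eqref{weakL},
\[
\wk{a^\alpha}\le1+C(\vr_0+\wk u_\infty)(1-\theta).
\]
For $t\le1$, the function $P(k+u-\Phi)$ varies in $\theta$ by $O(t^{1/2})$ in the weak norm. In that case we also have $\wk{a^\alpha-\sigma}\le Ct^{1/2}(1-\theta)$. For small $\ve$, both constants are independent of $\vr_0$. Put $\ell=\min\{1,t^\delta\}$ and $d=\ell(1-\theta)$. The definition of $\vr$ gives $\vr(t)/\vr(\tau_\alpha)\le1-2c_1d$ with some $c_1>0$. If $\vr_0$ and $\ve$ are small, the two bounds above imply $\wk{a^\alpha}\le\vartheta:=1+c_1d$. Then for every $\nu\ge0$,
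\[
\bigl(\vartheta\vr(t)/\vr(\tau_\alpha)\bigr)^m\le(1-c_1d)^m\les(d\br m)^{-\nu}.
\]
Since $\|a^\alpha\|_s\les1+E$, Lemma \ref{series} (ii) gives, for $\beta=0$ or $s$,
\begin{equation}\label{gain}
\|G\circ L_\alpha\|_\beta\les d^{-\nu}\vr(\tau_\alpha)^{-1}[G]_{\beta-\nu}(\tau_\alpha,y)+\wk G(\tau_\alpha,y)\,E(\theta).
\end{equation}

Let $H=W([\psi]_0+[\psi_t]_0)$, so that $\|\br t^{-2\delta}H\|_{L^2}\le\ve$. By \eqref{shiftnorm}, at time $\tau$ we have $[S\psi]_{-s}\les\vr^{-1}H/W$ and $[S\psi]_0\les\tau H/W$. Because $4(s-1)+3\delta<1/10$, interpolation gives
\[
\vr^{-2}[S\psi]_{3s-4}\les\min\{\tau,\tau^{1/10}\}H/W .
\]
Apply \eqref{gain} to $G=S^j\psi$. We take $(\beta,\nu)=(s,j+2-s)$ for $j=0,1,2$, and $(\beta,\nu)=(0,j+1-s)$ for $j=1,2$. In each case \eqref{shiftnorm} bounds $\vr^{-1}[G]_{\beta-\nu}$ by $C\vr^{-2}[S\psi]_{3s-4}$, apart from the constant term of $\psi$. We split that term off before applying \eqref{gain}. It is at most $H/W$, and for $\tau_\alpha\le1$ it is also at most $C\ve/W(0,x_0)$. With
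\[
B_\alpha(\theta)=\ell^{-3}(1-\theta)^{s-2}\min\{\theta t,(\theta t)^{1/10}\}\,(H/W)(\tau_\alpha,y),
\]
we arrive at
\begin{equation}\label{compose}
\begin{gathered}
\|\psi\circ L_\alpha\|_s\les B_\alpha+\ve/W(0,x_0)+\eta E,\\
(1-\theta)^j\|S^j\psi\circ L_\alpha\|_s+(1-\theta)^{j-1}\|S^j\psi\circ L_\alpha\|_0\les B_\alpha+\eta\,\theta\Omega E,\quad j=1,2 .
\end{gathered}
\end{equation}

\smallskip
{\it Step 4: the equation \eqref{ch2} in the strong norm.} Define
\[
\dn u=\|u(1)\|_0+\int_0^1\|u\|_s\,\Omega\,d\theta,\qquad\mathcal B_\alpha=\int_0^1B_\alpha\frac{d\theta}\theta .
\]
Since $\theta^{1/2}\Omega$ is nonincreasing, $\int_\theta^1\Omega\,d\theta'/\theta'\le2\Omega(\theta)$. Hence \eqref{strongL} gives $\int E\Omega\les\dn u$. By Fubini's theorem,
\[
\Bigl[\!\!\Bigl[\int_0^\theta g\,\frac{d\theta'}{\theta'}\Bigr]\!\!\Bigr]\les\int_0^1\bigl(\|g\|_0+(1-\theta)\|g\|_s\bigr)\frac{d\theta}\theta .
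\]
At $\theta=1$ we have $\psi\circ L=\psi(te^\sigma,x)$. Now \eqref{ch2}, \eqref{compose}, and Lemma \ref{series} (i) yield
\[
\dn u\les\mathcal B_1+\ve/W(0,x_0)+\|\psi\|_0(t,x)+\eta\dn u .
\]
By \eqref{diff},
\begin{align*}
u-\bar u={}&-(L-\bar L)\int_0^1S\psi\circ L_\alpha\,d\alpha\\
&+\int_0^\theta\Bigl\{(r-\bar r)\,S\psi\circ L+\bar r\,(L-\bar L)\int_0^1S^2\psi\circ L_\alpha\,d\alpha\Bigr\}\frac{d\theta'}{\theta'} .
\end{align*}
Each additional $S$ is accompanied by $L-\bar L$, whose weak norm is $O(\eta(1-\theta))$. This is the power of $1-\theta$ that \eqref{compose} requires. We conclude that
\begin{equation}\label{strongu}
\begin{gathered}
\dn u\les\mathcal J,\qquad\dn{u-\bar u}\les\eta\mathcal J,\\
\mathcal J:=\frac{\ve}{W(0,x_0)}+\|\psi\|_0(t,x)+\mathcal B_1+\int_0^1\mathcal B_\alpha\,d\alpha .
\end{gathered}
\end{equation}

\smallskip
{\it Step 5: the moments.} For fixed $x_0<x$ we have $k=\bar k+O(\ve)$ and $\D_\sigma k\asymp-1$. Thus $t\mapsto k$ is a diffeomorphism whose range contains all energies in the support of $F+h$. Our characteristics therefore carry all of $f$. By continuity in $x_0$, their endpoints also cover the support of $F$. On them $f=\mu(k)+h(x_0,v_0)$, where $v_0=1/P(k-\Phi(x_0))$, while $F=\mu(k+u(1))$ at the endpoint. By \eqref{ch2} and Lemma \ref{point}, $|u(1)|\les\ve/W(t,x)$. This proves $|f-F|\les\ve/W$.

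We change variables from $v_0$ to $k$ and from $k$ to the arrival time. This gives $\int v^{1-i}f(te^\sigma,x,v)\,dv=\int Q_{F+h}[u]\,dx_0$, where $x_0$ runs over the admissible values and
\[
Q_g[u]=-\frac{g(x_0,v_0)}{te^\sigma v_0}\,P\bigl(k+u(1)-\Phi(x)\bigr)^i\,\D_\sigma k .
\]
The integrand vanishes near the ends of the admissible interval. Let $Q_F'u$ be the part of $Q_F[u]$ that is linear in $u$. Then $\int Q_F'\bar u\,dx_0=\mathbf R_i\psi$. Indeed, by \eqref{weaku} and \eqref{Rtime}, both sides are the derivative of $M_i$ at zero in the direction $\psi$ when $h=0$. Consequently
\[
N_i=\int\bigl\{(Q_F[u]-Q_F[0]-Q_F'u)+Q_F'(u-\bar u)+(Q_h[u]-Q_h[0])\bigr\}dx_0 .
\]
The weak bounds \eqref{weaku} give $|N_i|\les\ve^2$, and clearly $|D_i|\les\|h\|_*$. Next we use Taylor's formula, Lemma \ref{series}, \eqref{strongk}, and \eqref{strongu}. As $\ve e^{-2\ga|x_0|}\les\eta$, we obtain
\begin{equation}\label{Npoint}
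[D_i]_0\les\frac{\|h\|_*}{\vr t}\int e^{-2\ga|x_0|}dx_0,\qquad[N_i]_0\les\frac1{\vr t}\int\eta\mathcal J\,dx_0 .
\end{equation}

\smallskip
{\it Step 6: integration in $t$ and $x$.} Multiply \eqref{Npoint} by $\br t^{-2\delta}W^{3/2}$, and recall that $W(t,x)\le W(0,x_0)\asymp e^{\ga|x_0|}$. The term $D_i$ and the first term of $\mathcal J$ give $\|h\|_*$ and $\ve^2$, respectively, times
\[
\br t^{-\delta}\,t^{-1}\int_{x-x_0\asymp t}e^{-\ga|x_0|/4}dx_0 .
\]
The $L^2_x$ norm of this function is $O(\br t^{-1/2-\delta})$, which lies in $L^2_t$. The second term of $\mathcal J$ gives at most $C\ve\br t^{-1/3}H(t,x)$, whose $L^2$ norm is $O(\ve^2)$.

By \eqref{Wloc}, the term $\mathcal B_\alpha$ gives at most $C\ve\int_0^1(1-\theta)^{s-2}\,\mathcal G_\theta\,d\theta/\theta$, where
\[
\mathcal G_\theta(t,x)=\frac{\min\{\theta t,(\theta t)^{1/10}\}}{\br t^\delta\ell^3\,t}\int\frac{H(\tau_\alpha,y)\,dx_0}{\br{x_0}^{1/3}(1+|x_0|/\br{\theta t})} .
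\]
The square of the last integral is at most $C\br{\theta t}^{1/3}\int H(\tau_\alpha,y)^2dx_0$. For fixed $\theta$ and $\alpha$, change variables from $(t,x,x_0)$ to $(\tau_\alpha,y,x-x_0)$. This map is injective and has Jacobian $\D_t\tau_\alpha=a^\alpha_1\tau_\alpha/t\asymp\theta$ in absolute value. For fixed $\tau_\alpha$, the last variable ranges over a set of length $O(t)$. Hence
\[
\|\mathcal G_\theta\|_{L^2}\les\ve\,\sup_{t>0}\frac{\min\{\theta t,(\theta t)^{1/10}\}\br{\theta t}^{1/6+2\delta}}{\br t^\delta\ell^3(\theta t)^{1/2}}
\les\ve\,\sup_{t>0}\frac{\min\{(\theta t)^{1/2},1\}}{\br t^\delta\ell^3}\les\ve\,\theta^\delta .
\]
Since $\theta^{\delta-1}(1-\theta)^{s-2}$ is integrable, $\tn{N_i}_+\les\ve^2$.
\end{proof}

\subsection{Asymptotic stability}\label{S2.4}

\begin{proof}[Proof of Theorem \ref{main}]
The electrons contribute the term $N_e=n(\Phi+\psi)-n(\Phi)-n'(\Phi)\psi$. By Lemma \ref{series},
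\[
[N_e]_0\les\wk\psi\|\psi\|_0,\qquad[\D_tN_e]_0\les\wk\psi\|\psi_t\|_0+\|\psi\|_0\wk{\psi_t}.
\]
We have $t\wk{\psi_t}\les\wk{S\psi}$ and $\|\psi\|_0\les\wk\psi+t[\psi_t]_0$. Lemma \ref{point} then gives $\|N_e\|_Y\les\|\psi\|_X^2$ for small $\psi$.

An ion with initial speed $v$ loses the momentum $v-v_r$ in the steady field. Therefore
\begin{equation}\label{momentum}
\int_0^\infty(D_1[g],\Phi')\,dt=\iint g\,(v-v_r)\,dx\,dv .
\end{equation}
Put $N_*=D_1[\D_xF]$. For $g=\D_xF=\mu'\Phi'$, the right side of \eqref{momentum} equals $\frac12\int\mu'(v_l-v_r)^2dk=b$.

Let $\mathcal K$ be the set of pairs $(\psi,\xi)$ with $\|\psi\|_X+|\xi|\le M\ve$. For such a pair, apply Lemma \ref{nonlinear} to $\psi$ and $h^\xi=f_0(\cdot+\xi,\cdot)-F$. Set
\[
N=D_1[h^\xi]+N_1-N_e,\qquad\zeta=\frac1b\int_0^\infty(N,\Phi')\,dt,
\]
and consider the map
\[
\mathcal T(\psi,\xi)=\bigl(\mathbf A^{-1}(N-\zeta N_*),\ \xi-\zeta\bigr).
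\]
Since $\|F(\cdot+\xi,\cdot)-F-\xi\D_xF\|_*\les\xi^2$, we have in the norm of $Y$
\begin{equation}\label{Nexp}
N=\xi N_*+D_1[h(\cdot+\xi,\cdot)]+O(M^2\ve^2).
\end{equation}
Thus $|\xi-\zeta|+\|N-\zeta N_*\|_Y\le C(\ve+M^2\ve^2)$. The source $N-\zeta N_*$ satisfies the hypothesis of Lemma \ref{linear}. Hence $\mathcal T$ maps $\mathcal K$ into itself if $M$ is large and $\ve$ is small.

The set $\mathcal K$ is convex, and it is compact and metrizable in the weak topology of $X_0\times\R$. Convergence in $\mathcal K$ implies locally uniform convergence of every $S^m\psi$, by Lemma \ref{point} and the Arzel\`a--Ascoli theorem. The characteristics then converge. So $N$ converges pointwise and, being bounded, weakly for the norm $\tn\cdot_+$. It follows that $\mathcal T$ is continuous, and the Schauder--Tychonoff theorem gives a fixed point $(\psi,x_*)$.

At the fixed point $\zeta=0$ and $\mathbf A\psi=N$. The latter is \eqref{eq2} for $\phi=\Phi+\psi$. The density is continuous, so $\phi_{xx}$ is continuous and $f\in C^1$. This is the required solution, translated by $x_*$. Lemmas \ref{point} and \ref{nonlinear} give \eqref{dec1}, while \eqref{momentum} and \eqref{Nexp} give \eqref{shift}. For two solutions, the maximum principle bounds the difference of the fields by the $L^\infty$ difference of the densities. Uniqueness follows by Gronwall's inequality.

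It remains to prove \eqref{dec2}, which is clear for $t\le1$. Divide \eqref{eq1} by $v$, integrate in $v$, and use the $x$-derivative of \eqref{eq2}. This gives
\[
\Bigl(-\D_{xx}+n'(\phi)-\int\frac f{v^2}\,dv\Bigr)\phi_x=-\D_tM_2 .
\]
The coefficient of order zero is $V''(\Phi)+O(\ve/W)$. Subtract $A(0)\Phi'=0$ and multiply by $\psi_x$. Since $V''(U)>0$, for a large fixed $R$ we get
\[
\|\psi_x(t)\|_{H^1}\les t^{-1}\|SM_2(t)\|_{L^2}+\ve e^{-\ga ct}+\|\psi_x(t)\|_{L^2(-\infty,R)} .
\]
We know that $\tn\psi+\tn{\psi_x}+\tn{M_2}\les\ve$. By the Sobolev inequality in $t$, the last term decays exponentially, and
\[
\|\psi(t)\|_{L^2}+\|SM_2(t)\|_{L^2}\les\ve t^{-1/2+4\delta},\quad t\ge1.
\]
Thus $\|\psi_x\|_{H^1}\les\ve t^{-3/2+4\delta}$. The inequality $\|\psi\|_{L^\infty}^2\le\|\psi\|_{L^2}\|\psi_x\|_{L^2}$ finishes the proof.
\end{proof}

\section{Spectrally Stable Shock Waves}\label{S3}

We now construct shock waves to which Theorem \ref{main} applies. A single electron temperature does not suffice. Indeed, $\log\rho_0$ is strictly convex, so $e^\varphi-\rho_0$ has at most two zeros, whereas $V'$ must have three. The simplest admissible choice is therefore \eqref{twoT}.

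Let $F_0\ge0$ be an even Gevrey function of mass one, supported in $(-1,1)$ and nonincreasing on $(0,1)$. Put
\[
Z_0(z)=\int\frac{F_0(w)}{(w+z)^2}\,dw .
\]
The sound speed $c_s>1$ is defined by $Z_0(c_s)=1$.

\begin{thm}\label{ex1}
There is $v_1>c_s$ with the following property. For each $\bar v\in(c_s,v_1)$ and each sufficiently small $T_c>0$, there is $\nu\in(0,1)$ such that \eqref{eq1}--\eqref{twoT} has a spectrally stable shock wave with $F^l(v)=F_0(v-\bar v)$.
\end{thm}

\begin{thm}\label{ex2}
For every $M>1$ there are an analytic function $n$ with $n'>0$ and a spectrally stable shock wave such that $\int F^rdv>M\int F^ldv$.
\end{thm}

\begin{rem}\rm
By Theorem \ref{main}, all these waves are nonlinearly asymptotically stable. In Theorem \ref{ex1} the amplitude is of order $\bar v-c_s$, and the cold electrons lie almost entirely downstream. As steady states, these waves are among those classified in \cite[Theorem 3.3]{STZ}, the electron distribution being a sum of two Maxwellians.
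\end{rem}

In both families $n'$ is large downstream, so the plasma there acts like a conductor. Subsection \ref{S3.1} makes this precise. Subsections \ref{S3.2} and \ref{S3.3} prove the two theorems.

\subsection{Reduction to a Dirichlet problem}\label{S3.1}

Fix $\mu$, $\ga>0$, and an interval $J=(x_-,0)$ with $-\infty\le x_-<0$. Consider shock waves $\Phi_j$ with this $\mu$ and with electron densities $n_j$. Their heights $U_j$ are assumed to stay away from the support of $\mu$.

\begin{lem}\label{stiff}
These shock waves are spectrally stable for large $j$ if the following hold:
\begin{enumerate}[(a)]
\item $4\ga^2<V_j''(0)$ for large $j$, $\Phi_j\to\Phi_*$ uniformly, and $e^{\ga x}\Phi_j'\to e^{\ga x}\Phi_*'$ in $L^2$. The function $\Phi_*'$ is continuous, positive on $J$, and zero elsewhere.
\item Outside any neighborhood of $\D J$, the functions $n_j'(\Phi_j)$ converge uniformly to a bounded function $m_*$ on $J$, and uniformly to $+\infty$ off $J$.
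\item If $x_-=-\infty$, then $m_*(-\infty)=1$, and $\Gamma(\la,\ka)=1-\ka^2-Z^l(\la,\ka)$ is bounded away from zero for $\re\ka=\ga$ and $\re\la\ge0$.
\item Let $A_*=-\D_{xx}+m_*-R_1$, where $R_1$ is formed with $\Phi_*$. If $\re\la\ge0$ and $\la\ne0$, then no nonzero $\psi\in H^1_\ga$ vanishes off $J$ and solves $A_*(\la)\psi=0$ in $J$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $n_j'(U_j)\to\infty$ while $Z^r$ stays bounded, (S1) holds for large $j$, and $V_j''(U_j)\to\infty$. We claim that for some $R$, uniformly for large $j$ and $\re\la\ge0$,
\begin{equation}\label{semi}
\|\psi\|_{H^1_\ga}+\bigl\|n_j'(\Phi_j)^{1/2}\psi\bigr\|_{L^2_\ga}\les\|A_j(\la)\psi\|_{H^{-1}_\ga}+\|\psi\|_{L^2(-R,R)} .
\end{equation}
The operator $R_1$ is uniformly bounded on $L^2_\ga$. Testing with $e^{-2\ga x}\bar\psi$ therefore gives \eqref{semi} with $\|\psi\|_{L^2_\ga}$ as the last term. By (b), the part of that term at distance at least $1$ from $J$ is absorbed. This settles the case of finite $x_-$.

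If $x_-=-\infty$, let $\chi$ be a cutoff that equals $1$ for $x\le-R_0-1$ and $0$ for $x\ge-R_0$. On the support of $\chi$, the operator $A_j$ agrees with the operator $\tilde A$ formed with $\Phi_j(\min\{x,-R_0\})$. For large $R_0$ and $j$, Lemma \ref{kernel} and (c) show that $\tilde A$ is uniformly invertible. Hence
\[
\|\chi\psi\|_{L^2_\ga}\les\|A_j\psi\|_{H^{-1}_\ga}+\|[\tilde A,\chi]\psi\|_{H^{-1}_\ga}.
\]
The commutator involves only the values of $\psi$ on $x\le-R_0$. Those on $x\le-R$ contribute $O(e^{-\ga(R-R_0)})\|\psi\|_{L^2_\ga}$. Taking $R$ large proves \eqref{semi}.

By \eqref{semi}, $A_j(\la)$ is semi-Fredholm for $\re\la\ge0$. Its index is zero, as it is invertible for large $\la$. If (S2) fails along a subsequence, there are $\la_j\ne0$ with $\re\la_j\ge0$ and $\psi_j$ such that $A_j(\la_j)\psi_j=0$ and $\|\psi_j\|_{L^2(-R,R)}=1$. By \eqref{semi}, a subsequence converges weakly in $H^1_\ga$ to some $\psi\ne0$ that vanishes off $J$.

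If $|\la_j|\to\infty$, then $R_1\psi_j\to0$. Thus $-\psi''+m_*\psi=0$ in $J$, which is impossible since $m_*\ge0$. A finite nonzero limit of $\la_j$ contradicts (d). If $\la_j\to0$, then $\psi$ and $\Phi_*'$ solve the same second order equation in $J$ and vanish at $0$, so they are proportional. But $A_j(0)\Phi_j'=0$ gives
\begin{equation}\label{orth}
\bigl(\la_j^{-1}K_1(\la_j)\psi_j,\Phi_j'\bigr)=0 .
\end{equation}
In the limit this contradicts \eqref{b} for $\Phi_*$.
\end{proof}

\subsection{Two electron temperatures}\label{S3.2}

In this subsection $\mu(k)=F_0(\sqrt{2k}-\bar v)$, and the letter $\delta>0$ is defined by $\delta^2=1-Z_0(\bar v)$. Thus $\delta\to0$ as $\bar v\downarrow c_s$. We have
\[
\Gamma(\la,\ka)=1-\ka^2-Z_0(z),\quad z=\bar v+\frac\la\ka,\qquad Z_0(z)=\int\frac{d\mathfrak m(w)}{z^2-w^2},
\]
where $d\mathfrak m=-wF_0'(w)\,dw$ is an even probability measure.

\begin{lem}\label{symbol}
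Let $\delta$ be small and $\re\la\ge0$.
\begin{enumerate}[(i)]
\item If $\delta/4\le\re\ka\le\delta/2$, then $|\Gamma(\la,\ka)|\gtrsim\delta|\ka|$.
\item $\Gamma(\la,\cdot)$ has exactly one zero $\ka_*$ in $\re\ka\ge\delta/4$. It is simple, and $\re\ka_*>\delta/2$.
\item If $\delta\to0$ and $|\la|/\delta^3\to\infty$, then $\delta^2/\Gamma(\la,\delta\ka)\to0$ in $L^2\cap L^\infty$ of the line $\re\ka=1/4$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Write $\ka=\ga+i\omega$, where we may assume $\omega\ge0$. Since $Z_0$ is bounded, it suffices to treat $|\Gamma|\le1/2$. If $|z|\ge\bar v$, then $|Z_0(z)|\le1-\delta^2$, and so $|\Gamma|\ge\omega^2-\ga^2+\delta^2\ge|\ka|^2$.

If $|z|<\bar v$, write $z=\bar v-c_1-ic_2$ with $c_1>0$. The condition $\re\la\ge0$ says that $\omega c_2\ge\ga c_1$. Put $\mathcal I=\int|z+w|^{-2}d\mathfrak m$. By the Cauchy--Schwarz inequality, $\mathcal I\ge|Z_0(z)|\ge1/2+\omega^2-\ga^2$. Since $zZ_0(z)=\int(z+w)^{-1}d\mathfrak m$,
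\begin{align*}
-\operatorname{Im}(z\Gamma)&=c_2(1+\omega^2-\ga^2+\mathcal I)+2\ga\omega(\bar v-c_1)\\
&\ge c_2(1+2\omega^2)+2\ga\omega(\bar v-c_1)\ge c_2+2\ga\omega\bar v .
\end{align*}
This proves (i) for $\omega\ge\ga$. For $\omega\le\ga$ we have $c_1\le c_2\les|\Gamma|$. Combining this with $|\Gamma|\ge\delta^2-\ga^2-C|z-\bar v|$ gives $|\Gamma|\gtrsim\delta^2$.

(ii) The function $\Gamma$ is holomorphic in $\re\ka>0$ and equals $-\ka^2+O(1)$. By (i), the number of zeros does not depend on $\la$. As $\la\to+\infty$, $\Gamma$ tends to $1-\ka^2$ locally uniformly.

(iii) By (i), the function is $O(1/|\ka|)$, so it is enough to prove convergence on bounded sets. Suppose that $\ka$ is bounded and $|\Gamma(\la,\delta\ka)|\les\delta^2$. Then $Z_0(z)=1+O(\delta^2)$, where $z=\bar v+\la/(\delta\ka)$ lies in a fixed sector $|\arg(z-\bar v)|\le\pi-c_0$. The equation $Z_0(z)=1$ forces $z^2$ to be real, so its only roots off the cut are the simple roots $\pm c_s$. Hence $|z-c_s|\les\delta^2$, which means $|\la|\les\delta^3$.
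\end{proof}

\begin{proof}[Proof of Theorem \ref{ex1}]
Let $V_0(\varphi)=\int_0^\varphi(e^z-\rho_0(z))\,dz$. Then $V_0'(0)=0$ and $V_0''(0)=\delta^2$. By Jensen's inequality, $V_0'''(0)\le1-3(1-\delta^2)^2$. For small $\delta$, the function $V_0$ therefore has a first positive zero $U_0\asymp\delta^2$, and $g:=-V_0'(U_0)>0$. On $J=(-\infty,0)$, let $\Phi_*$ be the left half of the corresponding solitary wave, with its crest at $0$. For $x\ge0$ let $\Phi_*=U_0$. In the variable $X=\delta x$,
\begin{equation}\label{kdv}
\delta^{-2}V_0''(\Phi_*)\to1-3\Sigma,\qquad\Sigma=\operatorname{sech}^2(X/2),
\end{equation}
uniformly on $X\le0$ as $\delta\to0$. We take $\ga=\delta/4$ and $m_*=e^{\Phi_*}$. Lemma \ref{symbol} gives (c).

\smallskip
{\it Step 1: condition (d) holds for small $\delta$.} Suppose that there are nonzero solutions $\psi$, with $\la\ne0$ and $\re\la\ge0$, along a sequence $\delta\to0$. Write the equation as $\Gamma(\la,\D_x)\psi=\Pi\psi$ in $J$. By Lemma \ref{kernel}, $\Pi$ has norm $O(\delta^2)$ on $L^2_\ga$. Let $\psi_1=\Gamma(\la,\D_x)^{-1}(1_J\Pi\psi)$. The function $(\ka_*-\ka)/\Gamma$ is bounded and holomorphic in $\re\ka>\ga$, so the corresponding multiplier preserves supports in $x\ge0$. Hence $(\ka_*-\D_x)(\psi-\psi_1)=0$ in $J$. Since $\psi(0)=0$,
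\[
\psi=\psi_1-\psi_1(0)e^{\ka_*x}\quad\text{in }J .
\]
Pass to the variable $X$, and let $\|\cdot\|$ be the norm of $L^2_{1/4}$ on $X<0$. By Plancherel's theorem and Lemma \ref{symbol} (ii),
\begin{equation}\label{repr}
\|\psi\|\les\|\delta^2/\Gamma(\la,\delta\,\cdot)\|_{L^2\cap L^\infty}\,\|\delta^{-2}\Pi\psi\| .
\end{equation}
By Lemma \ref{symbol} (iii), $\la/\delta^3$ must stay bounded. Note that $\int\mu'(k)(2k)^{-1}dk=\int\mu(k)(2k^2)^{-1}dk>0$. Along a subsequence, $\delta^{-2}K_1(\la)$ therefore converges in norm to $\la'\int_{-\infty}^X$ for some $\la'$ with $\re\la'\ge0$. By \eqref{kdv}, $\delta^{-2}\Pi\to3\Sigma$ in norm.

Normalize $\|\psi\|=1$. The equation bounds $\psi$ in $H^1_{1/4}$, and \eqref{repr} shows that a weak limit $\psi_\infty$ is nonzero. Its primitive $\Psi=\int_{-\infty}^X\psi_\infty\in L^2_{1/4}$ solves
\[
\Psi'''-(1-3\Sigma)\Psi'=\la'\Psi\quad\text{for }X<0,\qquad\Psi'(0)=0 .
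\]
We have $\re(\ka^3-\ka)<0$ on $\re\ka=1/4$. Hence $\ka^3-\ka=\la'$ has exactly one root with $\re\ka\ge1/4$, as it does for $\la'=0$. The solutions in $L^2_{1/4}$ thus form a space of dimension one. Direct substitution shows that it is spanned by the classical solution of the linearized Korteweg--de Vries equation (see \cite{PW}),
\[
\Psi=e^{\ka X}\bigl(\ka-\tanh(X/2)\bigr)^2 .
\]
For this function $\Psi'(0)=\ka^3-\ka=\la'$. Therefore $\la'=0$ and $\ka=1$, so that $\Psi$ is a nonzero multiple of $\Sigma$. On the other hand, $\psi$ and $\Phi_*'$ both vanish at $0$, so they satisfy the relation \eqref{orth}. In the limit it gives $\int_{-\infty}^0\Sigma\Sigma'\,dX=0$. This integral equals $1/2$, a contradiction.

\smallskip
{\it Step 2: the shock waves.} Fix a small $\delta$. For the density \eqref{twoT},
\[
V=V_0+\nu B,\qquad B(\varphi)=T_c(e^{\varphi/T_c}-1)-(e^\varphi-1)>0\quad\text{for }\varphi>0.
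\]
Choose $U_1>U_0$ below the support of $\mu$, with $V_0'<0$ on $[U_0,U_1]$. Let $\nu$ be the maximum of $-V_0/B$ on this interval, and let $U$ be the first point where it is attained. Since $-V_0/B\asymp T_c^{-1}(\varphi-U_0)e^{-\varphi/T_c}$, we have $0<U-U_0\les T_c$ and $\nu\to0$ as $T_c\to0$. Thus $V>0$ on $(0,U)$ and $V(U)=V'(U)=0$. The last equality gives $\nu e^{U/T_c}\to g$, and so
\[
n'(\varphi)=(1-\nu)e^\varphi+(g+o(1))\,T_c^{-1}e^{(\varphi-U)/T_c}.
\]
In particular $V''(U)>0$, and $V\to V_0$ in $C^2$ on compact subsets of $[0,U_0)$. We obtain a shock wave, which we normalize by $\Phi(-1)=\Phi_*(-1)$. Integrating $V''$ twice gives
\begin{equation}\label{layer}
V(U-z)\asymp\min\{z,z^2/T_c\}
\end{equation}
for small $z>0$, uniformly in $T_c$. By $\Phi'=\sqrt{2V(\Phi)}$, the profile passes from $U-z$ to $U-T_c$ within a distance $O(\sqrt z)$. After that it converges exponentially at a rate of order $T_c^{-1/2}$, and $n'(\Phi)\gtrsim1/T_c$. This gives (a) and (b) along any sequence $T_c\to0$, and Lemma \ref{stiff} applies.
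\end{proof}

\subsection{Strong shock waves}\label{S3.3}

\begin{proof}[Proof of Theorem \ref{ex2}]
Let $U=1$, and choose $k_*>1$ with $k_*/(k_*-1)>M^2$. Let $\mu$ have mass one and be supported close to $k_*$. Then $\rho_0(1)>M\rho_0(0)$. Put $n_*=\int_0^1\rho_0$. The function $V_*(\varphi)=\int_0^\varphi(n_*-\rho_0)$ is strictly concave and vanishes at $0$ and $1$. The solution of $\Phi_*'=\sqrt{2V_*(\Phi_*)}$ rises from $0$ to $1$ on a bounded interval $J=(x_-,0)$, and we extend it by constants. Define
\[
n_j(\varphi)=\alpha_j+\varphi/j-\beta_je^{-j\varphi}+\beta_j'e^{j(\varphi-1)},
\]
where the constants are determined by $n_j(0)=\rho_0(0)$, $n_j(1)=\rho_0(1)$, and $\int_0^1n_j=n_*$. Then $\alpha_j\to n_*$, and $\beta_j$ and $\beta_j'$ have positive limits. Hence $V_j\to V_*$ uniformly, and \eqref{layer} and its analogue at $0$ hold with $T_c=1/j$. As in the preceding proof, we obtain shock waves satisfying (a) and (b) with $m_*=0$ and $\ga=1$. Only (d) remains to be checked.

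Integrating by parts in $k$ in \eqref{R1}, we find $R_1\psi=(\mathcal A\psi')'$, where
\[
\mathcal AE(x)=\int\mu(k)\int_{x_-}^xe^{-\la T(k,y,x)}\Bigl(\int_y^xp^3\Bigr)E(y)\,dy\,dk .
\]
For $E=\psi'$, the Dirichlet problem says that $E+\mathcal AE$ is constant and $\int_JE=0$. Since $\mathcal A$ is a Volterra operator, (d) means that the entire function
\[
\Delta(\la)=\int_J(1+\mathcal A)^{-1}1\,dx
\]
has no zero in $\re\la\ge0$ other than $\la=0$. The solution $\Phi_*'$ shows that $\Delta(0)=0$.

We compute $\Delta$ when $\mu$ is the Dirac mass at $k_*$. Let $\tau$ be the time along the orbit, starting at $x_-$, and let $v(\tau)$ be the speed. Put $\omega=\sqrt{n_*}$. Since $\rho_0(\Phi_*)=1/v$, we have $\ddot v+\omega^2v=1$. The derivative $\dot v=-\Phi_*'$ vanishes exactly at the ends of $J$. The transit time is therefore $\pi/\omega$, and $|J|=\int v\,d\tau=\pi/\omega^3$.

Let $E+\mathcal AE=1$, and put $\mathcal D=\la+\D_\tau$ and $z=v\,\mathcal AE$. The definition of $\mathcal A$ gives
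\[
\mathcal D\bigl(v^2\mathcal D(z/v)\bigr)=vE=v-z .
\]
By the equation for $v$, this is $\mathcal D^2z+\omega^2z=1$, with $z(0)=\dot z(0)=0$. Thus $z=\omega^{-1}\int_0^\tau e^{-\la\tau'}\sin(\omega\tau')\,d\tau'$, and
\[
\Delta(\la)=|J|-\int_0^{\pi/\omega}z\,d\tau=\frac1\omega\int_0^{\pi/\omega}\Bigl(\frac\pi\omega-\tau\Bigr)\sin(\omega\tau)\bigl(1-e^{-\la\tau}\bigr)d\tau .
\]
Whatever the amplitude, this is the dispersion function of Pierce's diode \cite{Pi} at the transit angle $\pi$. The weight in the integral is positive. Hence $\re\Delta(\la)>0$ for $\re\la\ge0$ with $\la\ne0$, and $\Delta'(0)>0$.

As the support of $\mu$ shrinks to $k_*$, the kernels of $\mathcal A$ converge uniformly after rescaling $J$ to a fixed interval. So $\Delta$ converges locally uniformly to the function just computed. For $\re\la\ge0$, the operators $(1+\mathcal A)^{-1}$ are uniformly bounded on $C(\bar J)$, and an integration by parts in $y$ gives $\mathcal A1=O(1/|\la|)$. Thus $\Delta=|J|+O(1/|\la|)$ uniformly in $\mu$. By Hurwitz's theorem, $\la=0$ is the only zero in $\re\la\ge0$ once $\mu$ is sufficiently concentrated. We fix such a $\mu$ and apply Lemma \ref{stiff}.
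\end{proof}

\end{document}
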